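\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BR}{\mathbb R}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BE}{\mathbb E}
\newcommand{\BK}{\mathbb K}
\newcommand{\HH}{\mathcal H}
\newcommand{\fP}{\mathfrak P}
\newcommand{\I}{{\rm i}}
\newcommand{\Id}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}

\title{Hourglasses and the Universality of the\\ Discrete Tacnode Process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When two liquid regions of a random tiling touch along a lattice direction, they form a split tacnode. Adler, Johansson and van Moerbeke computed the local statistics at such a point for a few exactly solvable domains. They found the {\em discrete tacnode process} and predicted that it is universal.

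This paper proves the prediction for lozenge and domino tilings. The dimer model may live on any weighted planar bipartite graph which agrees with the honeycomb or the square lattice in an hourglass-shaped piece. Throughout the critical window, the tiles near the neck of the hourglass converge in total variation to a discrete tacnode process, which in general has one more parameter than the known one. For lozenge tilings of polygons, the hourglass is forced by the limit shape, except in one explicit boundary configuration. The main tool is a sharp bound on the variance of linear statistics, valid for every polynomial ensemble and independent of the number of particles.
\end{abstract}

\tableofcontents

\vspace*{1cm}

A large random tiling separates into frozen and liquid regions. Its local statistics at a point of the arctic curve are expected to depend only on the local geometry of that curve. For polygons, Astala-Duse-Prause-Zhong \cite{ADPZ} found that six types of points can occur: smooth points, points of tangency with a side, ordinary cusps, cusps whose tangent is a lattice direction, and two kinds of tacnodes. The universality conjecture assigns a limit to each type; see \cite[Section 9]{ADPZ} and \cite[Lecture 19]{Gorin}. For lozenge tilings, the first three cases have been established under mild hypotheses, by Aggarwal-Huang \cite{AH} (Airy), Aggarwal-Gorin \cite{AG} (GUE-minors) and Huang-Yang-Zhang \cite{HYZ} (Pearcey).

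Tacnode statistics were first computed for non-intersecting walks and Brownian motions \cite{AFvM,DKZ,Joh,FV}. Adler-Johansson-van Moerbeke \cite{AJvM14} then found them in domino tilings of two overlapping Aztec diamonds, and set the goal of a universality theorem for tacnodes. In their regime the two liquid regions touch inside a single frozen phase; this is the {\em soft} tacnode.

The other kind is the {\em split} tacnode, where the common tangent is a lattice direction and separates two different frozen phases. Adler-Chhita-Johansson-van Moerbeke \cite{ACJvM} met it in the double Aztec diamond with bounded overlap. A larger family of limits, described by the {\em discrete tacnode kernel}, was then obtained for hexagons with two cuts \cite{AJvM18a,AJvM18b} and for skew-Aztec rectangles \cite{AJvM22}; see also \cite{AvM18,AvM23}. Each of these results rests on an exact formula for the whole domain. The kernel is predicted to be universal in \cite{AJvM22}, and the problem is raised again in \cite{HYZ}. The recent global analysis of polygons by Huang \cite{Huang} assumes a connected liquid region.

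The present paper proves universality at split tacnodes. The domain is required to contain an hourglass, and nothing is assumed about the rest of it. It may have holes, it need not have a limit shape, and it may even be an arbitrary weighted planar bipartite graph.

The closest earlier work is \cite{AG}, from which we take the idea of viewing part of the domain as a trapezoid with a random base. Each half of an hourglass, taken alone, produces a GUE-minor process. However, the weak convergence proved in \cite{AG} does not suffice for gluing the halves. The gluing reweights the product of the two laws by a factor which is in general unbounded, and which may even become singular in the limit. One needs a local limit theorem with tail bounds, and concentration of the random base up to a superpolynomially small probability. The first is obtained here by counting sign changes of B-splines. The second comes from the zeros of average characteristic polynomials, which show that the centre of mass of the base has fluctuations of order at most one.

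Soft tacnodes, and cusps with a lattice tangent, are not treated here.

\section{Hourglasses and main results}

\noindent{\bf The lattice.} Consider the vertices $(x,h)$ with $h\in\BZ$ and $x\in\BZ+\frac h2$, and join $(x,h)$ to $(x\pm\frac12,h+1)$. This is a rotated square lattice, and $h$ labels its {\em rows}. The edges between rows $2j$ and $2j+1$ are the {\em rungs of level $j$}. Fix $p\in[0,1]$. A rung has weight $p$ if it leans to the right going up, and $1-p$ otherwise. All other edges have weight $1$, and edges of weight $0$ are deleted.

For $p=0$ or $1$ this is the honeycomb lattice, whose perfect matchings are lozenge tilings. For $p=a^2/(1+a^2)$ it is gauge equivalent to the domino model of \cite{AJvM14}, with weight $a$ on vertical dominoes.

\medbreak
\noindent{\bf Hourglasses.} An {\em hourglass} $\HH$ of height $n$ and neck $\rho\ge0$ is the subgraph induced by finite intervals $R_h$ of the rows $-2n\le h\le 2(\rho+n)+1$, subject to two conditions.
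\begin{itemize}
\item[(a)] For $-n<j\le\rho+n$, the set $R_{2j-1}\cup R_{2j}$ spans a zig-zag path. Both ends of this path lie in $R_{2j}$ if $j>\rho$, and both lie in $R_{2j-1}$ if $j\le0$. If $1\le j\le\rho$, the left end lies in $R_{2j-1}$ and the right end in $R_{2j}$.
\item[(b)] A rung of level $j>\rho$ lies in $\HH$ as soon as its upper end does. A rung of level $j<0$ lies in $\HH$ as soon as its lower end does.
\end{itemize}
For lozenges, the example to keep in mind is two trapezoids whose short bases face each other across a parallelogram of height $\rho$. For dominoes, the trapezoids are replaced by Aztec rectangles. The two halves may have different widths.

A finite bipartite graph $G$ with positive edge weights {\em contains} $\HH$ if $\HH$ is a weighted subgraph of $G$, and $G$ has a planar drawing of the following kind. The hourglass is drawn as in the lattice, within a rectangle whose top and bottom sides carry its two extreme rows, and the rest of $G$ is drawn outside the rectangle. In particular, only the two extreme rows have further neighbours. The domains of \cite{ACJvM,AJvM18b,AJvM22} are examples.

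\medbreak
\noindent{\bf The particles.} The {\em particles} of a perfect matching of $G$ are the rungs of $\HH$ which it uses. The position of a particle is the abscissa of its lower end. If level $0$ has $r$ particles, then level $j$ has
$$\nu_j=r+\max(-j,\,0,\,j-\rho)$$
of them (see Section \ref{s2}); call their positions $X^j_1<\dots<X^j_{\nu_j}$. Let $\BP$ be the dimer measure of $G$, conditioned on having $r$ particles at level $0$, an event assumed to have positive probability. If the neck disconnects $G$, as it does in a simply connected domain, then $r$ is determined by $G$ and no conditioning is needed.

\medbreak
\noindent{\bf Two centres and two variances.} Put $N=n+r$. Let $y=(y_1<\dots<y_N)$ be the upper ends of the particles of the top level $\rho+n$, and let $y'$ be the lower ends of those of the bottom level $-n$. With $\bar y=\frac1N\sum y_i$, define
\begin{equation}\label{mv}
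\begin{aligned}
m_+&=\BE\,\bar y+n(\tfrac12-p),& v_+&=\frac1{N^2}\,\BE\sum_i(y_i-\BE\,\bar y)^2+n\bigl(p(1-p)-\tfrac1{12}\bigr),\\
m_-&=\BE\,\bar y'-n(\tfrac12-p),& v_-&=\frac1{N^2}\,\BE\sum_i(y'_i-\BE\,\bar y')^2+n\bigl(p(1-p)-\tfrac1{12}\bigr).
\end{aligned}
\end{equation}
The numbers $m_\pm$ locate the points where the two liquid regions reach the neck. The critical window of the tacnode is $m_+-m_-=O(\sqrt n)$.

\medbreak
\noindent{\bf The discrete tacnode process.} Fix integers $r,\rho\ge0$, and let $\phi_\pm$ be normal densities with means $\mu_\pm$ and variances $\sigma_\pm^2>0$. An array of real vectors $x^j=(x^j_1<\dots<x^j_{\nu_j})$ is {\em doubly interlacing} if the points of $x^{j-1}$ and $x^j$ alternate strictly for every $j$, the leftmost one belonging to $x^{j-1}$ when $1\le j\le\rho$. Write $\Delta(x)=\prod_{i<l}(x_l-x_i)$. The process ${\cal T}(r,\rho;\mu_\pm,\sigma_\pm)$ is the random array whose levels $-k,\dots,\rho+k$ have, for each $k\ge1$, a joint density proportional to
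\begin{equation}\label{density}
\Delta(x^{-k})\prod_i\phi_-(x^{-k}_i)\cdot\Id_{\text{doubly interlacing}}\cdot\Delta(x^{\rho+k})\prod_i\phi_+(x^{\rho+k}_i).
\end{equation}
The consistency of these laws is checked in Section \ref{s7}.

\medbreak
\noindent{\bf Main results.} The first theorem says that the four numbers (\ref{mv}) are all that the neck retains from the rest of the graph.

\begin{theorem}\label{main}
Fix $r,\rho\ge0$. Let $G_n$ contain an hourglass of height $n\to\infty$ and neck $\rho$, with any $p=p_n\in[0,1]$. Suppose that for some integers $x_n$:
\begin{itemize}
\item[\rm(i)] all rows $R_h$ lie within distance $O(n)$ of $x_n$;
\item[\rm(ii)] the rows $R_0,\dots,R_{2\rho+1}$ extend a distance $\gg\sqrt n$ on both sides of $x_n$;
\item[\rm(iii)] $(m_\pm-x_n)/\sqrt n\to\mu_\pm\in\BR$ and $v_\pm/n\to\sigma_\pm^2>0$.
\end{itemize}
Let $U^j_i$ be independent uniform variables on $[0,1]$, independent of the matching. Then for every $k$ the array
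$$\Bigl(\frac{X^j_i+U^j_i-x_n}{\sqrt n}\Bigr)_{-k\le j\le\rho+k,\ 1\le i\le\nu_j}$$
converges in total variation to the corresponding levels of ${\cal T}(r,\rho;\mu_\pm,\sigma_\pm)$.
\end{theorem}

Hypothesis (iii) holds along subsequences as soon as $m_\pm=x_n+O(\sqrt n)$ and $v_\pm\ge cn$. For $r=0$ the limit is a pair of independent GUE-minor processes.

To identify the limit, set
\begin{equation}\label{Edef}
E_\pm(z)=e^{\frac12\sigma_\pm^2z^2\pm\mu_\pm z},\qquad
\omega(dz)=\frac{E_+(z)E_-(z)}{z^\rho}\frac{dz}{2\pi\I},\qquad
A=\Bigl[\int z^{a+b}\omega(dz)\Bigr]_{a,b=0}^{r-1}.
\end{equation}
In complex integrals, $\int$ runs upwards along $1+\I\BR$, and $\oint$ runs counterclockwise along the circle of radius $\frac12$ about $0$. For a function $F$ of $z$, put
$$\Theta_\ell[F]=\frac1{\ell!\,\det A}\int\!\cdots\!\int\Delta(z_1,\dots,z_\ell)^2\prod_{\alpha=1}^\ell F(z_\alpha)\,\omega(dz_\alpha),\qquad\Theta_{-1}=0.$$

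\begin{theorem}\label{kernel}
One has $\det A\ne0$, and ${\cal T}(r,\rho;\mu_\pm,\sigma_\pm)$ is a determinantal point process on $\BZ\times\BR$ with kernel
\begin{equation}\label{K}
\begin{aligned}
\BK(i,x;j,y)={}&-\Id_{i<j}\,\Id_{x<y}\,\frac{(y-x)^{j-i-1}}{(j-i-1)!}\\
&+\oint\frac{du}{2\pi\I}\int\frac{dv}{2\pi\I}\,\frac{u^i}{v^j}\,\frac{E_-(v)e^{vy}}{E_-(u)e^{ux}}\,\frac1{v-u}\,\Theta_r\Bigl[\frac{v-z}{u-z}\Bigr]\\
&+\oint\frac{du}{2\pi\I}\int\frac{dv}{2\pi\I}\,\frac{u^{\rho-j}}{v^{\rho-i}}\,\frac{E_+(v)e^{-vx}}{E_+(u)e^{-uy}}\,\frac1{v-u}\,\Theta_r\Bigl[\frac{v-z}{u-z}\Bigr]\\
&+\int\frac{du}{2\pi\I}\int\frac{dv}{2\pi\I}\,\frac{E_+(u)E_-(v)}{u^{\rho-i}v^{j}}\,e^{vy-ux}\,\Theta_{r-1}\bigl[(u-z)(v-z)\bigr]\\
&-\oint\frac{du}{2\pi\I}\oint\frac{dv}{2\pi\I}\,\frac{u^iv^{\rho-j}}{E_-(u)E_+(v)}\,e^{vy-ux}\,\Theta_{r+1}\Bigl[\frac1{(u-z)(v-z)}\Bigr].
\end{aligned}
\end{equation}
For $\sigma_\pm^2=\frac12$, $\mu_+=0$ and $\mu_-=-\beta/2$, this equals $2^{1+i-j}\,{\mathbb L}^{\rm dTac}(j,-2y;i,-2x)$, where ${\mathbb L}^{\rm dTac}$ is the discrete tacnode kernel of \cite{AJvM18b}, as written in \cite[Proposition 1.1]{AvM18}.
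\end{theorem}

So, up to an affine change of the space variable, the known process is the case $\sigma_+=\sigma_-$. The additional parameter $\sigma_+/\sigma_-$ is the counterpart of the curvature ratio in the asymmetric soft tacnode of Ferrari-Vet\H o \cite{FV}.

\medbreak
\noindent{\bf Polygons.} For lozenge tilings of polygons, the hourglass can be read off from the limit shape. Use coordinates $(x,t)$ in which the edges of the triangular lattice are $(1,0)$ and $(\pm\frac12,1)$. Angles refer to the usual equilateral picture. The particles are the {\em vertical lozenges}, that is, those bisected by a horizontal line.

The height function is constant along horizontal sides of tiles, and changes like $x$ along slanted sides. Thus it increases by $1$ across a vertical lozenge. Let $\fP$ be a simple polygon with sides in the lattice directions, which is a limit of rescaled tileable polygons. By Cohn-Kenyon-Propp \cite{CKP}, the rescaled height functions converge uniformly, in probability, to a limit shape $H$. It is the unique maximizer of the integral of a concave function of $\nabla H$, among Lipschitz functions with the given boundary values and with
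\begin{equation}\label{slopes}
H_x\ge0,\qquad|H_t|\le\tfrac12(1-H_x).
\end{equation}
The liquid region is the open set where $H$ is smooth and these inequalities are strict.

An interior point $(x_0,0)$ of $\fP$ is a {\em split tacnode} if the following holds near it, after adding a constant to $H$. There are continuous functions $g_\pm\ge0$, vanishing exactly at $x_0$, such that
\begin{equation}\label{split}
H(x,t)=\tfrac12|t|\sgn(x-x_0)\qquad\text{for }-g_-(x)\le t\le g_+(x),
\end{equation}
and the regions $t>g_+(x)$ and $t<-g_-(x)$ are liquid. Formula (\ref{split}) describes the two frozen phases which enter the tacnode from each side. We assume that
\begin{equation}\label{reflex}
\text{no side of $\fP$ on the line $t=0$ has reflex angles at both ends.}
\end{equation}

Section \ref{s8} shows that the common tangent extends to a chord joining two reflex corners. This chord cuts $\fP$ into polygons $\fP_+$ and $\fP_-$. Let $P_n$ be tileable lattice polygons with the same sequence of side directions as $\fP$, whose vertices are within $o(n)$ of those of $n\fP$. Let $\rho$ be the vertical distance between the two corresponding corners of $P_n$; after a reflection, the left one is at least as high as the right one. Let $r$ be the number of vertical lozenges on each horizontal lattice line across the neck between these corners. We take $r$ and $\rho$ independent of $n$. For small $\eta>0$ put
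\begin{equation}\label{sigma}
\sigma_\pm^2=\frac1{\eta^2}\int(x-x_0)^2H_x(x,\pm\eta)\,dx-\frac\eta{12},
\end{equation}
where the integral is over the horizontal chord of $\fP$ through $(x_0,\pm\eta)$.

\begin{theorem}\label{polygon}
Let $\fP$ have a split tacnode at $(x_0,0)$ and satisfy (\ref{reflex}).

{\rm(i)} For large $n$, $P_n$ contains an hourglass of height $\lfloor\eta n\rfloor$ and neck $\rho$, for which $m_\pm=nx_0+o(n)$ and $v_\pm/n\to\sigma_\pm^2>0$. If $(m_\pm-x_n)/\sqrt n\to\mu_\pm$, then the vertical lozenges, centred at $x_n$ and scaled by $\sqrt n$, converge to ${\cal T}(r,\rho;\mu_\pm,\sigma_\pm)$ in the sense of Theorem \ref{main}.

{\rm(ii)} Suppose in addition that $\fP_\pm$ satisfy the genericity assumption of \cite{AH}, recalled in Section \ref{s8}, that $n\fP_\pm$ are translates of lattice polygons, and that the vertices of $P_n$ are within a bounded distance of those of $n\fP$. Then this convergence holds with $x_n=nx_0$ and $\mu_\pm=0$.
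\end{theorem}

In the setting of (ii), $r$ and $\rho$ are automatically bounded, so fixing them only amounts to choosing a subsequence. Condition (\ref{reflex}) is of the same nature as the requirement in \cite{AG} that a side be flanked by two angles of $120^\circ$.

\medbreak
\noindent{\bf A variance inequality.} The following estimate is what allows the graph outside the hourglass to be arbitrary.

\begin{theorem}\label{variance}
Let $J$ be a finite subset of an interval of length $L$. Let $g_1,\dots,g_N$ be real functions on $J$ such that $W(y)=\det[g_i(y_j)]$ is non-negative, and not identically zero, on the tuples $y_1<\dots<y_N$ in $J$. Give $y$ the law proportional to $\Delta(y)W(y)$. Then for every $1$-Lipschitz function $f$, the sum $S=\sum_if(y_i)$ satisfies
$$\Var S\le\frac{L^2}4,\qquad{\rm Prob}\bigl(|S-\BE S|\ge t\bigr)\le2e^{-2t^2/L^2}.$$
\end{theorem}

The constant $\frac14$ is sharp for every $N$: take $|J|=N+1$, $f(x)=x$, and omit the first or the last point with probability $\frac12$ each.

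\section{From dimers to interlacing particles, via B-splines}\label{s2}

\noindent{\bf Interlacing.} From the zig-zag path $R_{2j-1}\cup R_{2j}$, remove the upper ends of the particles of level $j-1$ and the lower ends of those of level $j$. The remaining vertices must be matched along the path. This is possible, and then in one way only, exactly when all remaining segments have an even number of vertices. Equivalently, the removed vertices alternate between the two rows, the first lying in the row of the left end of the path and the last in the row of its right end. In the neck, there may also be none. By (a), this gives the numbers $\nu_j$ and the double interlacing of the ends of the particles.

By (a) and (b), one can descend through the upper half of $\HH$ without meeting its walls. At each level, the upper ends move by $\mp\frac12$, with weights $p$ and $1-p$, to distinct lower ends. Then one chooses any interlacing set with one point fewer. For $0\le k\le n$ and $s=r+k$, let $Z_+(\xi\mid y)$ be the total weight of the $n-k=N-s$ steps which lead from $y$ to upper ends $\xi=(\xi_1<\dots<\xi_s)$ at level $\rho+k$.

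Define $Z_-(\xi'\mid y')$ in the same way for the lower ends $\xi'$ at level $-k$. The map $(x,h)\mapsto(\frac12-x,2\rho+1-h)$ preserves the weighted lattice and exchanges the two halves. We therefore state the intermediate results mostly for the upper half.

\medbreak
\noindent{\bf Discrete B-splines.} For a finitely supported function $f$ on $\BZ$ or $\BZ+\frac12$, put
$$\partial f(x)=f(x-\tfrac12)-f(x+\tfrac12),\qquad\hat f(\theta)=\sum_xf(x)e^{\theta x},$$
so that $\widehat{\partial f}=2\sinh(\theta/2)\hat f$. For $y_1<\dots<y_N$ in $\BZ+\frac12$, define the finitely supported function $M_y$ by
\begin{equation}\label{spline}
\partial^{N-1}M_y=(N-1)!\sum_{i=1}^N\frac{\delta_{y_i}}{\prod_{l\ne i}(y_i-y_l)}.
\end{equation}
It exists because the right hand side, a divided difference, annihilates polynomials of degree less than $N-1$. The Hermite-Genocchi formula for divided differences gives
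\begin{equation}\label{HG}
\hat M_y(\theta)=\Bigl(\frac\theta{2\sinh(\theta/2)}\Bigr)^{N-1}\BE\,e^{\theta\sum_iw_iy_i},
\end{equation}
where $w$ is uniform on the simplex $\{w_i\ge0,\ \sum w_i=1\}$. Thus $M_y$ has mass $1$ and mean $\bar y$.

The right hand side of (\ref{spline}) has $N-1$ sign changes. By the discrete Rolle theorem, $\partial$ adds at least one sign change to any non-zero finitely supported function. Convolution with
$$B=p\,\delta_{-1/2}+(1-p)\,\delta_{1/2}$$
adds none, since it samples the piecewise linear interpolation. Hence, for all $q\ge0$,
\begin{equation}\label{signs}
\partial^\ell(M_y*B^{*q})\ \text{ has at most $\ell$ sign changes,}\qquad0\le\ell\le N-1.
\end{equation}
In particular $M_y$ is a probability distribution.

The next formula is a lattice version of the spline formula of Olshanski \cite{Ol}; for $p=0$, compare Borodin-Olshanski \cite{BO}.

\begin{proposition}\label{cone}
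With $f_i=M_{(y_1,\dots,y_{N-s+i})}*B^{*(N-s)}$, one has
\begin{equation}\label{Psi}
Z_+(\xi\mid y)=\frac{\Delta(y)}{\prod_{i<N}i!}\,\Psi_+(\xi\mid y),\qquad\Psi_+(\xi\mid y)=\det\bigl[\partial^{i-1}f_i(\xi_j)\bigr]_{i,j=1}^s.
\end{equation}
Moreover, $\Delta(\xi)\Psi_+(\xi\mid y)/\prod_{i<s}i!$ is a probability distribution in $\xi$. Under it, for $s\ge1$, the mean of $\bar\xi$ is $\bar y+(N-s)(\frac12-p)$.
\end{proposition}

\begin{proof}
Let $s=N$. By (\ref{spline}), the determinant vanishes unless $\xi=y$. For $\xi=y$ it is triangular and equals $\prod_{i<N}i!/\Delta(y)$. So (\ref{Psi}) holds, and we descend by induction.

Moving to the lower ends convolves each row of the determinant with $B$. This follows from multilinearity, since terms with two equal upper ends vanish. Next, for any $F_1,\dots,F_s$, and with $\xi_0=-\infty$,
$$\sum_{x_1<\xi_1<x_2<\dots<\xi_{s-1}<x_s}\det[F_i(x_j)]_{i,j=1}^s=\det\Bigl[\sum_{x>\xi_{j-1}}F_i(x)\Bigr]_{i,j=1}^s.$$
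For $F_i=\partial^{i-1}(f_i*B)$, the first column is $(1,0,\dots,0)^\top$. Since $\sum_{x>\xi}\partial F(x)=F(\xi)$, the remaining minor is $\Psi_+$ with $s-1$ in place of $s$.

For the last two assertions, apply the Cauchy-Binet formula to $\Delta(\xi)=\det[\xi_j^a]_{a=0,\dots,s-1}$ and to $s\bar\xi\,\Delta(\xi)=\det[\xi_j^a]_{a=0,\dots,s-2,s}$. The resulting matrices are triangular. Indeed, $\sum_xx^a\partial^{i-1}f_i(x)$ equals $0$ for $a<i-1$, equals $(i-1)!$ for $a=i-1$, and equals $i!$ times the mean of $f_i$ for $a=i$.
\end{proof}

\section{Polynomial ensembles and the variance inequality}

In this section we prove Theorem \ref{variance}. For orthogonal polynomial ensembles, bounds of this kind follow from the Christoffel-Darboux formula \cite{PS}. Hardy \cite{Hardy} treats more general polynomial ensembles through their recurrence coefficients. Here positivity is the only input.

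\begin{proof}[Proof of Theorem \ref{variance}]
{\it Step 1: Reductions.} Enlarge the interval slightly, and add points to $J$ at which all $g_i$ vanish. We may then assume $J\subset(0,L)$ and $|J|\ge N+2$. Replace $g_i(x)$ by $\sum_{u\in J}e^{-(x-u)^2/\varepsilon}g_i(u)$. Since the Gaussian kernel is strictly totally positive, the Cauchy-Binet formula makes $W$ strictly positive. The law of $y$ converges as $\varepsilon\to0$. So we may assume $W>0$ on all increasing tuples.

\smallskip
{\it Step 2: Zeros.} Let $\pi\ne0$ be a real polynomial of degree at most $N+1$ such that
\begin{equation}\label{orth}
\sum_{x\in J}\pi(x)g_i(x)=0,\qquad1\le i\le N.
\end{equation}
We claim that $\pi$ changes sign at least $N$ times on $J$. It then has at least $N$ distinct zeros in $(0,L)$.

Let $g=(g_1,\dots,g_N)$ and $J'=\{x\in J:\pi(x)\ne0\}$, a non-empty set. Any $N$ of the vectors $g(x)$ are independent, so $|J'|>N$. With fewer than $N$ sign changes, $J'$ could be split into exactly $N$ non-empty consecutive blocks, on each of which $\pi$ has constant sign. The $N$ vectors $\sum_{x\in\text{block}}|\pi(x)|g(x)$ would have positive determinant, by multilinearity. But (\ref{orth}) makes them dependent. This proves the claim.

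\smallskip
{\it Step 3: The case $f(x)=x$.} Put $T=\sum y_i$ and $\chi(z)=\prod(z-y_i)$, and define
$$P(z)=\BE\,\chi(z),\qquad Q(z)=\BE\bigl[\chi(z)(z+T-\BE T)\bigr].$$
Both satisfy (\ref{orth}). Indeed, let $D(y,x)$ be either $\Delta(y)\chi(x)$ or $\Delta(y)\chi(x)(x+T-\BE T)$. It is antisymmetric in all its $N+1$ variables. The sum in (\ref{orth}) is proportional to
$$\sum_{(y,x)\in J^{N+1}}D(y,x)\,g_1(y_1)\cdots g_N(y_N)\,g_i(x),$$
which changes sign when $y_i$ and $x$ are exchanged.

By Step 2, $P$ has simple zeros $z_1,\dots,z_N\in(0,L)$. Since
$$Q(z)-zP(z)=\Cov(\chi(z),T)=-z^{N-1}\Var T+\text{lower order terms},$$
we have
$$R(z):=\frac{Q(z)}{P(z)}=z-\sum_{i=1}^N\frac{c_i}{z-z_i},\qquad\sum_ic_i=\Var T.$$
For every real $\theta$, the polynomial $Q-\theta P$ has degree $N+1$ and at least $N$ zeros in $(0,L)$. All its zeros are therefore real. So ${\rm Im}\,R$ does not vanish in the upper half-plane. It is positive there, because $R(z)\sim z$ at infinity, and this forces $c_i\ge0$.

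Moreover $R(0)\le R(L)$. Otherwise choose $\theta$ with $R(L)<\theta<R(0)$. Then $R-\theta$ vanishes somewhere in $(-\infty,0)$ and somewhere in $(L,\infty)$, which gives $Q-\theta P$ at least $N+2$ zeros. The inequality $R(0)\le R(L)$ reads
$$L\ge\sum_ic_i\Bigl(\frac1{z_i}+\frac1{L-z_i}\Bigr)\ge\frac4L\Var T.$$

\smallskip
{\it Step 4: General $f$.} The increasing tuples form a distributive lattice under the coordinatewise order. Suppose that two coordinates $a<b$ can each be moved to the next point of $J$, so that $a<a'<b<b'$. Keep the other coordinates fixed, and always list tuples in increasing order. The three-term Pl\"ucker relation gives
$$W(a,b)W(a',b')=W(a,a')W(b,b')+W(a,b')W(a',b)\ge W(a,b')W(a',b).$$
The same holds for $\Delta$. For positive weights, these local inequalities imply the FKG lattice condition \cite{FKG}. As in Newman \cite{Newman}, we apply the FKG inequality to the increasing functions $T+S$ and $T-S$, and get $\Var S\le\Var T\le L^2/4$.

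Finally, tilting the law by $e^{\theta S}$ replaces $g_i$ by $e^{\theta f}g_i$, which preserves the hypotheses. Hence $\frac{d^2}{d\theta^2}\log\BE e^{\theta S}\le L^2/4$ for all $\theta$. So $\BE e^{\theta(S-\BE S)}\le e^{\theta^2L^2/8}$, and Markov's inequality gives the tail bound.
\end{proof}

\section{Concentration at the two ends of the hourglass}

From here until the end of Section \ref{s6}, we translate so that $x_n=0$. All rows then lie in $[-Cn,Cn]$.

Remove from $G$ the inner rows of $\HH$ and the vertices $y,y'$, and let $W(y,y')$ be the total weight of the perfect matchings of what remains. On pairs of $N$-tuples, define the probability measure
\begin{equation}\label{Q}
\BQ(y,y')\propto\Delta(y)\,W(y,y')\,\Delta(y').
\end{equation}
It describes the graph in which the neck has been cut and each half has been closed off.

\begin{lemma}\label{compare}
For every function $f$ on $[-Cn,Cn]$, with total variation ${\rm TV}(f)$,
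$$\Bigl|\BE_\BP\sum_if(y_i)-\BE_\BQ\sum_if(y_i)\Bigr|\le2r\bigl(\sup|f|+{\rm TV}(f)\bigr).$$
\end{lemma}

\begin{proof}
Let $G'$ be obtained from $G$ by erasing the part of $\HH$ strictly between rows $0$ and $2\rho+1$. Take sets $\xi\subset R_{2\rho+1}$ and $\xi'\subset R_0$ with $r$ elements each. In the dimer model on $G'\setminus(\xi\cup\xi')$, the pair $(y,y')$ has weight $W(y,y')Z_+(\xi\mid y)Z_-(\xi'\mid y')$. The law of $(y,y')$ under $\BP$ is a mixture of these laws. So is $\BQ$, because $\sum_\xi\Delta(\xi)Z_+(\xi\mid y)$ is proportional to $\Delta(y)$, by Proposition \ref{cone}. It therefore suffices to compare two of these laws.

Superimpose independent matchings for two choices of $(\xi,\xi')$. One sees doubled edges, cycles, and at most $2r$ paths, whose endpoints lie in $R_0\cup R_{2\rho+1}$. Orient the first matching from the colour of the even rows to the other colour, and the second one oppositely. Let $\Sigma$ be the horizontal segment across the rectangle through the midpoints of the top rungs. The difference of the two values of $\sum f(y_i)$ is a sum over the crossings of $\Sigma$. Each crossing contributes $\pm f$ at the upper end of the rung, according to its direction.

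Exchanging the two matchings along all cycles is a weight-preserving involution. So the cycles contribute zero on average. Each path can be completed to a simple closed curve through the erased band, away from $\Sigma$. By the Jordan curve theorem, its crossings alternate in direction along $\Sigma$. It thus contributes at most $\sup|f|+{\rm TV}(f)$ in absolute value.
\end{proof}

For a fixed configuration $y$, put
$$m(y)=\bar y+n(\tfrac12-p),\qquad v(y)=\frac1{N^2}\sum_i(y_i-\bar y)^2+n\bigl(p(1-p)-\tfrac1{12}\bigr).$$

\begin{proposition}\label{conc}
There is $c>0$ such that, for large $n$,
\begin{equation}\label{good}
|m(y)-m_+|+|v(y)-v_+|\le n^{1/4}
\end{equation}
holds with $\BQ$-probability at least $1-e^{-c\sqrt n}$. The analogous statement holds for $y'$.
\end{proposition}

\begin{proof}
Under $\BQ$, the law of $y$ is proportional to $\Delta(y)W_+(y)$, where $W_+(y)=\sum_{y'}W(y,y')\Delta(y')$. We use the following form of Kasteleyn's theorem \cite[Theorem 4.1]{Lam}, \cite{Speyer}. Consider a weighted planar bipartite graph in a disc, whose boundary vertices have degree one and the same colour. Then the partition functions of the matchings which cover all inner vertices and a prescribed set of boundary vertices are the maximal minors of a real matrix.

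Erase the inner rows of $\HH$. Inside the rectangle, attach to the bottom row a honeycomb trapezoid with $N$ levels, narrowing upwards. By the case $p=s=0$ of (\ref{Psi}), it can absorb the vertices $y'$ in $\Delta(y')/\prod_{i<N}i!$ ways. Also inside the rectangle, attach a pendant vertex to each vertex of the top row. These pendant vertices lie in order on one face, and serve as boundary vertices. The matchings which cover exactly those at $y$ have total weight $W_+(y)/\prod_{i<N}i!$. Hence $W_+(y)=\det[g_i(y_j)]$ for suitable $g_i$, and Theorem \ref{variance} applies with $L=2Cn$.

Let $b=\BE_\BP\,\bar y$. The functions $x/N$ and $(x-b)^2/N^2$ have Lipschitz constant $O(1/n)$ on $[-Cn,Cn]$. So $\bar y$ and $N^{-2}\sum(y_i-b)^2$ are within $\frac14n^{1/4}$ of their $\BQ$-means, except with probability $e^{-c\sqrt n}$. By Lemma \ref{compare}, these means differ from the $\BP$-means by $O(1)$. It remains to note that $\sum(y_i-\bar y)^2=\sum(y_i-b)^2-N(\bar y-b)^2$.
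\end{proof}

\section{Scaling limit of the discrete B-splines}

Limits of continuous B-splines go back to Curry-Schoenberg \cite{CS}. We need convergence of all differences, together with tail bounds. Thanks to (\ref{signs}), both follow from the ordinary central limit theorem.

\begin{lemma}\label{local}
Let $f_n$ be finitely supported probability distributions on $\BZ$ or $\BZ+\frac12$, and let $Y_n$ have law $f_n$. Suppose that $Y_n/\sqrt n$ converges in law to a normal density $\phi$, and that $\sup_n\BE e^{2|Y_n|/\sqrt n}<\infty$. Suppose also that, for each $\ell$, $\partial^\ell f_n$ has at most $\ell$ sign changes when $n$ is large. Then for each $\ell$, with $\phi_\ell=(-1)^\ell\phi^{(\ell)}$,
$$\lim_{n\to\infty}\ \sup_x\,e^{|x|/\sqrt n}\,\Bigl|n^{(\ell+1)/2}\partial^\ell f_n(x)-\phi_\ell\bigl(x/\sqrt n\bigr)\Bigr|=0.$$
\end{lemma}

\begin{proof}
Let $F_{n,\ell}(u)=n^{(\ell+1)/2}\partial^\ell f_n(x)$ for $\sqrt n\,u\in[x-\frac12,x+\frac12)$. Then
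\begin{equation}\label{diff}
F_{n,\ell+1}(u)=\sqrt n\,\Bigl(F_{n,\ell}\bigl(u-\tfrac1{2\sqrt n}\bigr)-F_{n,\ell}\bigl(u+\tfrac1{2\sqrt n}\bigr)\Bigr).
\end{equation}
Moving the differences onto a test function shows that $F_{n,\ell}\to\phi_\ell$ as distributions.

The zero set ${\cal Z}_\ell$ of $\phi_\ell$ is that of a rescaled Hermite polynomial. It consists of $\ell$ simple zeros, and ${\cal Z}_\ell\cap{\cal Z}_{\ell+1}=\emptyset$. Fix a small $\delta>0$, and test $F_{n,\ell}$ against non-negative bumps on both sides of each zero. For large $n$, we find that $F_{n,\ell}$ changes sign within $\delta$ of each zero, in the same direction as $\phi_\ell$. This uses up all its sign changes. Therefore
\begin{equation}\label{samesign}
F_{n,\ell}\,\phi_\ell\ge0\quad\text{outside the $\delta$-neighbourhood of }{\cal Z}_\ell.
\end{equation}

By (\ref{diff}) and (\ref{samesign}), $F_{n,\ell}$ is eventually monotone on any interval at positive distance from ${\cal Z}_{\ell+1}$. Monotone functions which converge as distributions to a continuous function converge locally uniformly. So $F_{n,\ell}\to\phi_\ell$ locally uniformly off ${\cal Z}_{\ell+1}$, for every $\ell$.

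A point of ${\cal Z}_{\ell+1}$ is not in ${\cal Z}_{\ell+2}$, so $F_{n,\ell+1}$ is uniformly bounded near it. There (\ref{diff}) gives $|F_{n,\ell}(u)-F_{n,\ell}(u')|=O(|u-u'|+n^{-1/2})$. Hence the convergence is locally uniform on all of $\BR$.

For the tails, take $u_0$ to the right of ${\cal Z}_0,\dots,{\cal Z}_{\ell+1}$. For large $n$, the functions $F_{n,0},\dots,F_{n,\ell}$ are non-negative and non-increasing on $[u_0,\infty)$. For $u\ge u_0$ and $1\le j\le\ell$, (\ref{diff}) and the moment bound give
$$F_{n,j}(u+2)\le\int_{u+1}^\infty F_{n,j}\le F_{n,j-1}(u),\qquad F_{n,0}(u+2)\le\int_{u+1}^\infty F_{n,0}=O(e^{-2u}).$$
Thus $F_{n,\ell}(u)=O(e^{-2u})$ as $u\to\infty$, uniformly in $n$. The left tail follows by reflection.
\end{proof}

\begin{proposition}\label{Psilimit}
Fix $s\ge1$, and assume (i) and (iii) of Theorem \ref{main}. Put
$$\psi_\pm(u)=\sigma_\pm^{-s(s-1)}\Delta(u)\prod_i\phi_\pm(u_i),\qquad\|\xi\|=\sum_i|\xi_i|.$$
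Then, uniformly in $\xi$ and in all $y$ satisfying (\ref{good}),
$$n^{s(s+1)/4}\,\Psi_+(\xi\mid y)=\psi_+\bigl(\xi/\sqrt n\bigr)+o(1)\,e^{-\|\xi\|/\sqrt n}.$$
\end{proposition}

\begin{proof}
It suffices to treat an arbitrary sequence $y=y(n)$ satisfying (\ref{good}). We check that each $f_i$ in (\ref{Psi}) satisfies the hypotheses of Lemma \ref{local} with $\phi=\phi_+$. The sign changes are controlled by (\ref{signs}). Deleting at most $s$ points of $y$ changes $m(y)$ and $v(y)$ by $O(1)$. So it is enough to consider $M_y*B^{*(N-s)}$.

Let $\zeta_i$ be independent standard exponential variables, with sum $\zeta$. The vector $w_i=\zeta_i/\zeta$ is uniform on the simplex and independent of $\zeta$. The numbers $a_i=(y_i-\bar y)/N$ are bounded and have sum zero, and
\begin{equation}\label{dirichlet}
\sum_ia_i\zeta_i=\frac\zeta N\Bigl(\sum_iw_iy_i-\bar y\Bigr).
\end{equation}
Here $\zeta/N\to1$ in probability, and the central limit theorem applies to the left hand side. By (\ref{HG}), for fixed real $\tau$,
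$$\hat M_y\Bigl(\frac{\I\tau}{\sqrt n}\Bigr)\hat B\Bigl(\frac{\I\tau}{\sqrt n}\Bigr)^{N-s}=\exp\Bigl(\I\tau\frac{m(y)}{\sqrt n}-\frac{\tau^2}2\Bigl(\frac1n\sum_ia_i^2-\frac1{12}+p(1-p)\Bigr)\Bigr)+o(1).$$
The inner bracket is $v(y)/n$. So the right hand side tends to $e^{\I\tau\mu_+-\tau^2\sigma_+^2/2}$.

For real $\theta$, the first factor in (\ref{HG}) is at most $1$. Apply Jensen's inequality to $\zeta$ in (\ref{dirichlet}). Whenever all $|\theta a_i|\le\frac12$, this gives
$$e^{-\theta\bar y}\hat M_y(\theta)\le\BE\,e^{\theta\sum a_i\zeta_i}=\prod_i\frac1{1-\theta a_i}\le e^{\theta^2\sum a_i^2}.$$
Also $\hat B(\theta)\le e^{\theta(1/2-p)+\theta^2/8}$. Taking $\theta=\pm2/\sqrt n$ yields the moment bound.

Now apply Lemma \ref{local} to each entry of the determinant (\ref{Psi}), and use
$$\det\bigl[(-1)^{i-1}\phi_+^{(i-1)}(u_j)\bigr]_{i,j=1}^s=\psi_+(u).$$
\end{proof}

\section{Scaling limit of the particle process}\label{s6}

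\begin{proof}[Proof of Theorem \ref{main}]
Fix $k\ge1$ and put $s=r+k$. Let $\Omega$ consist of $\nu_j$ rungs of the lattice at each level $-k\le j\le\rho+k$, and let ${\rm wt}(\Omega)$ be the product of their weights. Let $\xi$ be its upper ends at level $\rho+k$, and $\xi'$ its lower ends at level $-k$. Put $I_n(\Omega)=1$ if the rungs are disjoint, their ends interlace as in Section \ref{s2}, and those of levels $0,\dots,\rho$ lie in $\HH$. Put $I_n(\Omega)=0$ otherwise.

The walls impose no condition at the other levels. So, by (\ref{Psi}) and (\ref{Q}),
\begin{equation}\label{exact}
\BP(\Omega)\propto{\rm wt}(\Omega)\,I_n(\Omega)\sum_{y,y'}W(y,y')Z_+(\xi\mid y)Z_-(\xi'\mid y')\propto{\rm wt}(\Omega)\,I_n(\Omega)\,\Lambda_n(\xi,\xi'),
\end{equation}
where
$$\Lambda_n(\xi,\xi')=n^{s(s+1)/2}\,\BE_\BQ\bigl[\Psi_+(\xi\mid y)\,\Psi_-(\xi'\mid y')\bigr].$$

On the event that $y$ and $y'$ both satisfy the bound of Proposition \ref{conc}, use Proposition \ref{Psilimit} for each factor. The complementary event has probability at most $2e^{-c\sqrt n}$. On it we use two trivial facts. First, $\Psi_\pm$ are bounded in terms of $s$, because $|\partial^{i-1}f_i|\le2^{i-1}$. Second, their product vanishes unless $\|\xi\|+\|\xi'\|\le2sCn$. With $c'=\min(1,c/(4sC))$, we obtain, uniformly in $\xi$ and $\xi'$,
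\begin{equation}\label{Lambda}
\Lambda_n(\xi,\xi')=\psi_+\bigl(\xi/\sqrt n\bigr)\,\psi_-\bigl(\xi'/\sqrt n\bigr)+o(1)\,e^{-c'(\|\xi\|+\|\xi'\|)/\sqrt n}.
\end{equation}

By (\ref{exact}), the density of the array in the theorem at a point $u=(u^j_i)$ is proportional to
$$D_n(u)=\sum_\Omega{\rm wt}(\Omega)\,I_n(\Omega)\,\Lambda_n(\xi,\xi'),$$
where the sum is over the choices of rungs with lower ends $\lfloor\sqrt n\,u^j_i\rfloor$. The weights ${\rm wt}(\Omega)$ in this sum add up to $1$.

Suppose the coordinates of $u$ are distinct. By hypothesis (ii), for large $n$ every $I_n(\Omega)$ in the sum equals the indicator that $u$ is doubly interlacing. So (\ref{Lambda}) shows that $D_n$ converges almost everywhere to a positive multiple of (\ref{density}).

When $I_n(\Omega)=1$, interlacing places every particle within a bounded distance of the convex hull of $\xi\cup\xi'$. So (\ref{Lambda}) also gives $D_n(u)=O(e^{-c'\max|u^j_i|})$, uniformly in $n$. By dominated convergence, $D_n$ converges in $L^1$. The limit has a finite, positive integral. Hence the normalized densities converge in $L^1$ as well.
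\end{proof}

\section{The discrete tacnode kernel as a sum of double integrals}\label{s7}

This section proves Theorem \ref{kernel}. For $m\in\BZ$, define
$$\Phi^\pm_m(x)=\int\frac{dz}{2\pi\I}\frac{E_\pm(z)e^{\mp zx}}{z^m},\qquad P^\pm_m(x)=\oint\frac{dz}{2\pi\I}\frac{e^{\pm zx}}{z^{m+1}E_\pm(z)},\qquad\gamma_m=\int z^{-m}\omega(dz).$$
Then $\Phi^\pm_0=\phi_\pm$, and
$$\Phi^-_{m+1}(x)=\int_{-\infty}^x\Phi^-_m,\qquad\Phi^+_{m+1}(x)=\int_x^\infty\Phi^+_m.$$
The $P^\pm_m$ are Hermite polynomials. They vanish for $m<0$, and satisfy $P^\pm_0=1$ and $(P^\pm_m)'=\pm P^\pm_{m-1}$. From $\int_\BR\Phi^\pm_m(x)e^{\pm zx}dx=z^{-m}E_\pm(z)$ one gets
\begin{equation}\label{pairing}
\int_\BR\Phi^\pm_{-a}P^\pm_b=\delta_{ab}\quad(a,b\ge0),\qquad\int_\BR\Phi^-_a\Phi^+_b=\gamma_{a+b-\rho}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{kernel}]
{\it Step 1: Non-intersecting paths.} Fix $k$, and restrict (\ref{density}) to arrays in $(-R,R)$. The indicator that levels $j$ and $j+1$ interlace is the determinant of the matrix $\Id(x^j_a<x^{j+1}_b)$. Here one adjoins the point $R$ to $x^{j+1}$ when $j<0$, and the point $-R$ to $x^j$ when $j\ge\rho$. The two outer factors of (\ref{density}) are proportional to
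$$\det\bigl[\Phi^-_{c-k}(x^{-k}_i)\bigr]\quad\text{and}\quad\det\bigl[\Phi^+_{d-k}(x^{\rho+k}_i)\bigr],\qquad-r<c,d\le k.$$
So the array consists of $r+2k$ paths with transition kernel $\Id(x<y)$. Among them, $k$ enter at $-R$ above the neck, and $k$ leave at $R$ below it. Let each path wait at an isolated site of its own before entering or after leaving.

The Eynard-Mehta theorem \cite{EM,BR} now applies. Its kernel is the first line of (\ref{K}), plus a sum of products of sink functions at $(i,x)$ and source functions at $(j,y)$, with the inverse Gram matrix as coefficients.

At level $j$, the sources at $-R$ give the functions $(y+R)^{j-\rho-d}/(j-\rho-d)!$, for $1\le d\le k$, read as $0$ when the exponent is negative. By Taylor's formula, a unitriangular change of basis, independent of $j$, turns them into $P^+_{j-\rho-d}(y)$. Likewise the sinks at $R$ become $P^-_{-i-c}(x)$, for $1\le c\le k$. As $R\to\infty$, the other sources and sinks converge locally uniformly to $\Phi^-_{j+c}(y)$ and $\Phi^+_{\rho-i+d}(x)$.

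Order the sources as $\Phi^-$ with $c\le0$, then $\Phi^-$ with $c\ge1$, then $P^+$, and order the sinks in the same way. By (\ref{pairing}), the Gram matrix converges to
$$\begin{pmatrix}[\gamma_{c+d}]&[\gamma_{c+d}]&0\\ [\gamma_{c+d}]&[\gamma_{c+d}]&I\\0&I&0\end{pmatrix}.$$
The upper left block is $A$, up to the order of its indices, and the determinant is $\pm\det A$. This determinant is a non-zero multiple of the integral of (\ref{density}). Hence $\det A\ne0$, and the kernels converge as $R\to\infty$.

\smallskip
{\it Step 2: Inverting the Gram matrix.} Replace all the sources $\Phi^-$, and the sinks $\Phi^+$ with $d\le0$, by
$$\widetilde\Phi^-_c(j,y)=\Phi^-_{j+c}(y)-\sum_{d\ge1}\gamma_{c+d}P^+_{j-\rho-d}(y),\qquad
\widetilde\Phi^+_d(i,x)=\Phi^+_{\rho-i+d}(x)-\sum_{c\ge1}\gamma_{c+d}P^-_{-i-c}(x).$$
This removes all blocks except $A$ and the two identity blocks. So the kernel is the first line of (\ref{K}), plus
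\begin{equation}\label{sums}
\sum_{c\ge1}P^-_{-i-c}(x)\widetilde\Phi^-_c(j,y)+\sum_{d\ge1}\Phi^+_{\rho-i+d}(x)P^+_{j-\rho-d}(y)+\sum_{a,b=0}^{r-1}\widetilde\Phi^+_{-a}(i,x)(A^{-1})_{ab}\widetilde\Phi^-_{-b}(j,y).
\end{equation}
All sums are finite, and the result does not depend on $k$. This proves that the laws (\ref{density}) are consistent.

\smallskip
{\it Step 3: The double integrals.} Put ${\cal C}(u,v)=\sum_{a,b}u^a(A^{-1})_{ab}v^b$. Insert the integral representations in (\ref{sums}), and sum the geometric series $\sum_{c\ge1}u^{c-1}v^{-c}=1/(v-u)$. The terms of types $P^-\Phi^-$, $\Phi^+P^+$, $\Phi^+\Phi^-$ and $P^-P^+$ become the four integrals of (\ref{K}), by the classical identities of Heine type
$$\begin{aligned}
{\cal C}(u,v)&=\Theta_{r-1}\bigl[(u-z)(v-z)\bigr],\\
\frac1{v-u}-\int\frac{{\cal C}(v,z)\,\omega(dz)}{z-u}&=\frac1{v-u}\,\Theta_r\Bigl[\frac{v-z}{u-z}\Bigr],\\
\int\frac{\omega(dz)}{(z-u)(z-v)}-\iint\frac{{\cal C}(z,z')\,\omega(dz)\,\omega(dz')}{(z-u)(z'-v)}&=\Theta_{r+1}\Bigl[\frac1{(u-z)(v-z)}\Bigr].
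\end{aligned}$$
To check them, write each left hand side, up to sign, as a bordered determinant of $A$ divided by $\det A$. Then apply the Cauchy-Binet formula, together with
$$\det\bigl[1,z_\alpha,\dots,z_\alpha^{r-1},(z_\alpha-u)^{-1}\bigr]_{\alpha=1}^{r+1}=\frac{(-1)^r\Delta(z)}{\prod_\alpha(z_\alpha-u)}.$$

Finally, let $\sigma_\pm^2=\frac12$, $\mu_+=0$ and $\mu_-=-\beta/2$. Then $E_+(2z)=e^{z^2}$ and $E_-(2z)=e^{z^2+\beta z}$. Doubling all integration variables turns (\ref{K}), term by term, into $2^{1+i-j}\,{\mathbb L}^{\rm dTac}(j,-2y;i,-2x)$.
\end{proof}

\section{Split tacnodes of polygons}\label{s8}

We first recall the result of Aggarwal-Huang \cite{AH}, which is used only for part (ii) of Theorem \ref{polygon}. A {\em tangency location} is a point of the arctic curve where the tangent is a lattice direction. Their genericity assumption is the following:
\begin{itemize}
\item the arctic curve has no tacnode, and no cusp is a tangency location;
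\item some lattice direction is not parallel to any line through two distinct cusps;
\item the arctic curve meets the boundary only at tangency locations, and $\nabla H$ is continuous at all its other points.
\end{itemize}
Suppose a polygon satisfies this assumption, and its dilate by $n$ is a tileable lattice polygon. Their concentration theorem \cite[Section 3]{AH} states that, for all $\delta,D>0$ and large $n$, the height function is everywhere within $n^\delta$ of $nH(\cdot/n)$, with probability at least $1-n^{-D}$.

\begin{proof}[Proof of Theorem \ref{polygon}]
Translate so that $x_0=0$.

\smallskip
{\it Step 1: $H$ vanishes on the whole horizontal chord through the tacnode.} (For general results on the propagation of such creases, see De Silva-Savin \cite{DS}.) We use a comparison principle. Let $\lambda$ be an affine function satisfying (\ref{slopes}). If $H\le\lambda$ on the boundary of a rectangle in $\fP$, then $H\le\lambda$ inside. Indeed, $\nabla H$ has average $\nabla\lambda$ on the part of the rectangle where $H>\lambda$. By Jensen's inequality, replacing $H$ by $\lambda$ there does not decrease the entropy, and the maximizer is unique.

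Fix a small $\delta>0$, so that $H(-2\delta,0)=0$. Suppose that $H(x_1,0)<0$ at an interior point of the chord; then $x_1<-2\delta$. Take a thin rectangle $[x_1,-\delta]\times[-\eta',\eta']$ in $\fP$, with $H=-|t|/2$ on its right side. Since $H_x\ge0$, we have $H\le-|t|/2$ throughout. So $H$ is strictly negative on the other three sides. For small $\varepsilon>0$, it follows that $H\le\varepsilon(x+\delta)$ on the boundary, and hence inside. This contradicts $H(-2\delta,0)=0$. The right half of the chord is treated symmetrically.

\smallskip
{\it Step 2: The hourglass.} Let $c$ be the left end of the chord. Let $\vartheta_\pm$ be the angles at $c$ between the chord and the boundary, measured inside $\fP_\pm$. They are multiples of $60^\circ$, with sum at most $300^\circ$.

Neither angle is $60^\circ$. Along such a side one would have $H=|t|/2$, whereas $H\le H(-\delta,t)=-|t|/2$ for small $|t|$. So $c$ is a reflex corner. Either both angles are $120^\circ$, or one is $120^\circ$ and the other $180^\circ$. In the latter case, a horizontal side leads from $c$ to a corner which is convex, by (\ref{reflex}). There $H=0$, so the same argument shows that its angle is $120^\circ$.

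The right end is similar. Thus each of $\fP_\pm$ has a horizontal side which contains the chord and has angles of $120^\circ$ at both ends. It follows that, for small $\eta$ and large $n$, $P_n$ contains an hourglass with $p=0$, neck $\rho$ and height $\lfloor\eta n\rfloor$. Level $0$ passes through the right corner, and level $\rho$ through the left one.

At level $j$, the abscissa of a lozenge exceeds that of the corresponding rung by $j/2$, up to a fixed translation. This shear accounts for the terms $\pm n(\frac12-p)$ in (\ref{mv}). So, up to $O(1)$, the numbers $m_\pm$ are the expected centres of mass of the two extreme levels, in the coordinates of the polygon.

\smallskip
{\it Step 3: The parameters.} For $0<t\le\eta$, the density $H_x(\cdot,t)$ has mass $t$ on the chord at height $t$. Call its centre of mass $e(t)$. By the limit shape theorem, the hourglass truncated at height $\lfloor tn\rfloor$ has $m_+=ne(t)+o(n)$.

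On the other hand, this truncation changes $m_+$ by $O(1)$ only. Indeed, the measure (\ref{Q}) of the truncated hourglass is proportional to
$$\Delta(\xi)\,\Delta(\xi')\,\BE_\BQ\bigl[\Psi_+(\xi\mid y)\,\Psi_-(\xi'\mid y')\bigr].$$
By the last assertion of Proposition \ref{cone}, the $\BQ$-mean of $m(y)$ is therefore unchanged. Lemma \ref{compare} transfers this to $\BP$.

So $e(t)$ is constant. By (\ref{split}) and the values $\mp t/2$ of $H$ on the two walls, the support of $H_x(\cdot,t)$ shrinks to $0$ as $t\to0$. Hence $e\equiv0$ and $m_+=o(n)$.

The limit shape theorem now gives $v_+/n\to\sigma_+^2$, with $\sigma_+^2$ as in (\ref{sigma}). A density with values in $[0,1]$ and mass $\eta$ has second moment at least $\eta^3/12$, with equality only for the indicator of an interval. Our chord meets the liquid region, where $0<H_x<1$. So $\sigma_+^2>0$. The same arguments apply to the lower half. Part (i) now follows from Theorem \ref{main}, after changing the scale from $\sqrt{\eta n}$ to $\sqrt n$.

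\smallskip
{\it Step 4: Part (ii).} After a bounded translation, $n\fP_+$ is a lattice polygon. By Step 1, its boundary heights are the values of $nH(\cdot/n)$, up to a constant. Rounding $nH(\cdot/n)$ down to the permitted residues modulo $1$ gives a height function, by (\ref{slopes}). So $n\fP_+$ is tileable. Its limit shape is the restriction of $H$, by uniqueness. By \cite{AH}, its expected height is $nH(\cdot/n)+O(n^{1/3})$.

Consider the intersection of $n\fP_+$ with the part of $P_n$ above the neck. On its boundary, the height functions of both polygons are deterministically within $O(1)$ of $nH(\cdot/n)$. Here we use that the height of $P_n$ varies only by $r$ along level $\rho$. Uniformly random height functions are stochastically monotone in their boundary values \cite{CEP}. So the two expected heights differ by $O(1)$ throughout the intersection.

Summation by parts along the top level, together with $e\equiv0$, gives $\BE\sum y_i=O(n^{4/3})$ in the coordinates of the polygon. Thus $m_+=O(n^{1/3})$, and likewise $m_-=O(n^{1/3})$. Part (i) applies with $x_n=0$ and $\mu_\pm=0$.
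\end{proof}

\noindent{\bf Remark.} Every value of $\mu_+-\mu_-$ can be reached from any polygon in Theorem \ref{polygon}, without the genericity assumption. Cut $P_n$ along level $\rho$, and slide the upper part horizontally by an integer $d_n=o(n)$. This only translates $y$ in (\ref{Q}). So Proposition \ref{conc} holds with $m_++d_n$ in place of $m_+$. If $(m_++d_n-m_-)/\sqrt n\to\beta$, the argument of Section \ref{s6} shows that the new domain is tileable, and that its limit is the discrete tacnode process with $\mu_+-\mu_-=\beta$. In the setting of part (ii), one can take $d_n=\lfloor\beta\sqrt n\rfloor$.

\begin{thebibliography}{99}

\bibitem{ACJvM} M. Adler, S. Chhita, K. Johansson and P. van Moerbeke, Tacnode GUE-minor processes and double Aztec diamonds, Probab. Theory Related Fields 162 (2015).

\bibitem{AFvM} M. Adler, P. L. Ferrari and P. van Moerbeke, Nonintersecting random walks in the neighborhood of a symmetric tacnode, Ann. Probab. 41 (2013).

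\bibitem{AJvM14} M. Adler, K. Johansson and P. van Moerbeke, Double Aztec diamonds and the tacnode process, Adv. Math. 252 (2014).

\bibitem{AJvM18a} M. Adler, K. Johansson and P. van Moerbeke, Tilings of non-convex polygons, skew-Young tableaux and determinantal processes, Comm. Math. Phys. 364 (2018).

\bibitem{AJvM18b} M. Adler, K. Johansson and P. van Moerbeke, Lozenge tilings of hexagons with cuts and asymptotic fluctuations: a new universality class, Math. Phys. Anal. Geom. 21 (2018).

\bibitem{AJvM22} M. Adler, K. Johansson and P. van Moerbeke, A singular Toeplitz determinant and the discrete tacnode kernel for skew-Aztec rectangles, Ann. Appl. Probab. 32 (2022).

\bibitem{AvM18} M. Adler and P. van Moerbeke, Probability distributions related to tilings of non-convex polygons, J. Math. Phys. 59 (2018), arXiv:1810.04692.

\bibitem{AvM23} M. Adler and P. van Moerbeke, Double interlacing in random tiling models, J. Math. Phys. 64 (2023).

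\bibitem{AG} A. Aggarwal and V. Gorin, Gaussian unitary ensemble in random lozenge tilings, Probab. Theory Related Fields 184 (2022).

\bibitem{AH} A. Aggarwal and J. Huang, Edge statistics for lozenge tilings of polygons, II: Airy line ensemble, arXiv:2108.12874.

\bibitem{ADPZ} K. Astala, E. Duse, I. Prause and X. Zhong, Dimer models and conformal structures, arXiv:2004.02616.

\bibitem{BO} A. Borodin and G. Olshanski, The boundary of the Gelfand-Tsetlin graph: a new approach, Adv. Math. 230 (2012).

\bibitem{BR} A. Borodin and E. M. Rains, Eynard-Mehta theorem, Schur process, and their Pfaffian analogs, J. Stat. Phys. 121 (2005).

\bibitem{CEP} H. Cohn, N. Elkies and J. Propp, Local statistics for random domino tilings of the Aztec diamond, Duke Math. J. 85 (1996).

\bibitem{CKP} H. Cohn, R. Kenyon and J. Propp, A variational principle for domino tilings, J. Amer. Math. Soc. 14 (2001).

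\bibitem{CS} H. B. Curry and I. J. Schoenberg, On P\'olya frequency functions IV: the fundamental spline functions and their limits, J. Analyse Math. 17 (1966).

\bibitem{DKZ} S. Delvaux, A. B. J. Kuijlaars and L. Zhang, Critical behavior of nonintersecting Brownian motions at a tacnode, Comm. Pure Appl. Math. 64 (2011).

\bibitem{DS} D. De Silva and O. Savin, Minimizers of convex functionals arising in random surfaces, Duke Math. J. 151 (2010).

\bibitem{EM} B. Eynard and M. L. Mehta, Matrices coupled in a chain. I. Eigenvalue correlations, J. Phys. A 31 (1998).

\bibitem{FV} P. L. Ferrari and B. Vet\H o, Non-colliding Brownian bridges and the asymmetric tacnode process, Electron. J. Probab. 17 (2012).

\bibitem{FKG} C. M. Fortuin, P. W. Kasteleyn and J. Ginibre, Correlation inequalities on some partially ordered sets, Comm. Math. Phys. 22 (1971).

\bibitem{Gorin} V. Gorin, Lectures on Random Lozenge Tilings, Cambridge University Press, 2021.

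\bibitem{Hardy} A. Hardy, Polynomial ensembles and recurrence coefficients, arXiv:1709.01287.

\bibitem{Huang} J. Huang, Height fluctuations of lozenge tilings of polygons, arXiv:2609.04789.

\bibitem{HYZ} J. Huang, F. Yang and L. Zhang, Pearcey universality at cusps of polygonal lozenge tilings, Comm. Pure Appl. Math. 77 (2024).

\bibitem{Joh} K. Johansson, Non-colliding Brownian motions and the extended tacnode process, Comm. Math. Phys. 319 (2013).

\bibitem{Lam} T. Lam, Totally nonnegative Grassmannian and Grassmann polytopes, arXiv:1506.00603.

\bibitem{Newman} C. M. Newman, Normal fluctuations and the FKG inequalities, Comm. Math. Phys. 74 (1980).

\bibitem{Ol} G. Olshanski, Projections of orbital measures, Gelfand-Tsetlin polytopes, and splines, J. Lie Theory 23 (2013).

\bibitem{PS} L. Pastur and M. Shcherbina, Eigenvalue Distribution of Large Random Matrices, American Mathematical Society, 2011.

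\bibitem{Speyer} D. E. Speyer, Variations on a theme of Kasteleyn, with application to the totally nonnegative Grassmannian, arXiv:1510.03501.

\end{thebibliography}

\end{document}
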